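\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SpinC}{{\mathrm{Spin}}^c}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\HFKa}{\widehat{HFK}}
\newcommand{\CFDa}{\widehat{CFD}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\nbd}{\mathrm{nd}}
\newcommand{\sharpP}{\#\mathrm{P}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Filt}{\mathcal{F}}

\title{Heegaard Floer Homology and the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

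\begin{document}

\begin{abstract}
We prove that computing the dimension of the knot Floer homology of a
knot in $S^3$ is $\sharpP$-hard, even for slice knots of genus one with
trivial Alexander polynomial. The same holds for the Heegaard Floer
homology of integral homology three-spheres. Both results come from a
formula which is linear in the gluing data along a torus. In the second
part of the paper, we use Heegaard decompositions to realize the
permanent of a zero-one matrix as the dimension of the extremal knot
Floer group, in both the Heegaard and the instanton theories.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

In~\cite{OSTheta}, Ozsv\'ath and Szab\'o associate to a Heegaard
decomposition of a rational homology three-sphere a corrected count of
the points where the theta divisor crosses two tori in the Jacobian, one
for each handlebody. They show that these counts add up to a multiple of
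the Casson-Walker invariant. Heegaard Floer homology~\cite{OSDisks} and
knot Floer homology~\cite{OSKnots}, \cite{Rasmussen} are homological
refinements of counts of this kind. In this paper, we study how hard it
is to compute the refinements.

To put the question in context, recall that the Euler characteristic of
$\HFKa(K)$ is the Alexander polynomial. This is a determinant, and so it
can be computed from a diagram of $K$ in polynomial time. The homology
groups themselves can be computed too (see~\cite{MOS}, \cite{SarkarWang},
\cite{LOT}), but no polynomial bound is known for any of the algorithms.
For Khovanov homology there is a good reason for the corresponding
difficulty: its Euler characteristic, the Jones polynomial, is already
$\sharpP$-hard~\cite{JVW}. That argument is not available here. Nor is
hardness expected to come from the fact that $\HFKa$ detects the genus,
since the genus problem for knots in $S^3$ lies in both NP and
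co-NP~\cite{AHT}, \cite{Lackenby}. As far as we know, it has remained open
whether there is any complexity-theoretic obstruction to computing
$\HFKa(K)$ or $\HFa(Y)$ efficiently.

The {\em permanent} of an $n\times n$ matrix $A$ is
$$\per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n A_{i,\sigma(i)}.$$
By a theorem of Valiant~\cite{Valiant}, computing the permanent of a
zero-one matrix is $\sharpP$-complete. Accordingly, a function is
{\em $\sharpP$-hard} if such permanents can be computed in polynomial
time with the help of an oracle for it. A polynomial-time algorithm for
a $\sharpP$-hard function would imply $\mathrm{P}=\mathrm{NP}$.

We take Heegaard Floer groups with coefficients in $\F=\Z/2\Z$. Our first
result concerns only their total dimension, with no gradings specified.

\begin{theorem}
\label{thm:Knots}
The function which assigns to a diagram of a knot $K\subset S^3$ the
number $\dim\HFKa(K)$ is $\sharpP$-hard. It remains so when restricted to
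slice knots of genus at most one with trivial Alexander polynomial.
\end{theorem}

There is an analogous statement for closed three-manifolds.

\begin{theorem}
\label{thm:Closed}
The function which assigns to a surgery diagram of an integral homology
three-sphere $Y$ the number $\dim\HFa(Y)$ is $\sharpP$-hard. It remains so
when restricted to those $Y$ which are homology cobordant to $S^3$ and
have vanishing Casson invariant.
\end{theorem}

The proofs, which occupy Sections~\ref{sec:Links}-\ref{sec:Permanent},
resemble the scheme by which the Casson-Walker invariant is identified in
Sections~6 and~7 of~\cite{OSTheta}. There, a knot complement gives rise to
a one-manifold mapping to a torus, and the invariants of its fillings are
intersection numbers with curves. The invariants are therefore linear in
the gluing data, up to universal constants which can be found in model
cases. Bordered Floer homology~\cite{LOT} provides a homological analogue
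of this picture (see~\cite{HRW} for its formulation in terms of curves).
We apply it, in place of Dehn fillings, to the complements of connected
sums of figure-eight knots. Gluing these in along many tori at once makes
the dimension of Floer homology a polynomial in the gluing data. We
arrange for one coefficient to be a permanent times a universal constant,
and a model calculation shows that the constant is non-zero.

Several ingredients are borrowed. The closest earlier work is
Petkova's~\cite{Petkova}, where the splitting used in
Section~\ref{sec:Satellite} is established and applied to cables of thin
knots. Polynomial interpolation is a standard device in proofs of
$\sharpP$-hardness (see for example~\cite{JVW}). Borromean linking is used
to prove the NP-hardness of problems about sublinks in~\cite{dMRST}
and~\cite{KoenigTsvietkova}.

In Section~\ref{sec:Seifert}, we use a feature of~\cite{OSTheta}: the
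partition of a signed count of intersection points according to $\SpinC$
structures. If the partition separates all the points, then nothing can
cancel, and a determinant is replaced by a permanent. This gives an exact
formula, which holds also for the instanton knot homology $KHI$ of
Kronheimer and Mrowka~\cite{KM}.

\begin{theorem}
\label{thm:Top}
There is a polynomial-time algorithm which takes a square zero-one matrix
$A$ with ones on its diagonal, and returns a diagram of a knot
$K\subset S^3$ together with its genus $g$, so that
$$\dim_{\F}\HFKa(K,g)=\dim_{\C}KHI(K,g)=\per(A).$$
In particular, computing the dimension of $KHI(K,g)$ is $\sharpP$-hard.
\end{theorem}

One may compare this with the work of Greene and Levine~\cite{GreeneLevine}
on strong Heegaard diagrams. In their setting the differential vanishes
because all the generators have the same sign, so that the permanent which
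counts them is again a determinant. In ours it vanishes because they have
different $\SpinC$ structures.

The knots in Theorem~\ref{thm:Knots} are satellites, and the proof depends
on knowing dimensions exactly. We prove nothing about approximation, and we
leave the following open.

\begin{conjecture}
Computing $\dim\HFKa(K)$ is $\sharpP$-hard for hyperbolic knots.
\end{conjecture}


\section{Links associated to words}
\label{sec:Links}

In this section, we construct the links used in the proofs of
Theorems~\ref{thm:Knots} and~\ref{thm:Closed}.

Consider the strip $\Pi=\R\times[0,2)$, with base point $o=(0,0)$. For
$i=1,\dots,m$, let $p_i=(i,1)$ and $\rho_i=\{i\}\times[1,2]$. By recording
signed crossings with the segments $\rho_i$, we identify
$\pi_1(\Pi-\{p_1,\dots,p_m\},o)$ with the free group $F_m$ on
$x_1,\dots,x_m$. In $\R^2\times\R\subset S^3$, the rectangles
$D_i=\rho_i\times[0,1]$ are disjoint, so their boundaries $U_i$ form an
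unlink $U$. We refer to the last coordinate as the height.

\begin{defn}
\label{def:Link}
Let $\bw=(w_1,\dots,w_q)$ be a list of elements of $F_m$. Choose disjoint
closed intervals $I_1<\dots<I_q$ in $(0,1)$, and based loops
$$\gamma_j\colon I_j\longrightarrow \Pi-\{p_1,\dots,p_m\}$$
representing the $w_j$. Close up the graph of $\gamma_j$ by the semicircle
in $\{0\}\times(-\infty,0]\times\R$ with diameter $\{o\}\times I_j$. The
resulting $q$-component link in $S^3-U$, oriented so that the graphs run
upwards, is denoted $L(\bw)$.
\end{defn}

A homotopy of the loops induces an isotopy of $L(\bw)$ in the complement of
$U$. Thus, $L(\bw)\cup U$ depends only on $\bw$. Since $\Pi$ is
contractible, $L(\bw)$ by itself is an unlink.

Let $J_k$ be the connected sum of $2k$ figure-eight knots, so that $J_0$ is
the unknot. Each $J_k$ is slice, since the figure-eight knot has order two
in the concordance group. Given a tuple $\bk=(k_1,\dots,k_m)$ of
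non-negative integers, let
$$L(\bw;\bk)\subset S^3$$
be the link obtained from $L(\bw)$ by tying the strands which pass through
$D_i$ into the knot $J_{k_i}$, with zero framing, for each $i$.
Equivalently, we replace $\nbd(U_i)$ by the exterior of $J_{k_i}$,
interchanging meridian and longitude. This can be done for one $i$ at a
time. At each step the remaining components of $U$ still bound their disks,
so each step is an ordinary satellite operation with companion $J_{k_i}$.
Let $Y(\bw;\bk)$ be the three-manifold obtained by $+1$ surgery on every
component of $L(\bw;\bk)$.

\begin{prop}
\label{prop:Links}
The links $L(\bw;\bk)$ have the following properties.
\begin{enumerate}
\item If $k_i=0$, then setting $x_i=1$ in all the words does not change the
link. If $x_i$ does not occur in $\bw$, then the link is independent of
$k_i$. Unused variables may be discarded, and the others renumbered in
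order.
\item If no variable occurs in both $w$ and $w'$, then
$$L(ww';\bk)=L(w;\bk)\# L(w';\bk).$$
If no variable occurs in two different words of $\bw$, then $L(\bw;\bk)$ is
the split union of the knots $L(w_j;\bk)$.
\item The link $L(\bw;\bk)$ is concordant to an unlink, so $Y(\bw;\bk)$ is
homology cobordant to $S^3$. If the words lie in the commutator subgroup of
$F_m$, then each component has trivial Alexander polynomial, and
$Y(\bw;\bk)$ has vanishing Casson invariant.
\item A diagram of $L(\bw;\bk)$ can be constructed in time polynomial in
$m$, $q$, $\sum k_i$, and the total length $N$ of the words.
\end{enumerate}
\end{prop}

\begin{proof}
If $k_i=0$, we can erase $U_i$ and homotope the loops across $p_i$. If
$x_i$ does not occur, we can choose the loops to miss $\rho_i$, so that no
strands pass through $D_i$. This gives the first property.

For the second, let $\gamma$ traverse a loop for $w$ before height $1/2$ and
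a loop for $w'$ after it, each missing the segments of the variables which
it does not use. Then all the intersections of the knot with a given $D_i$
lie on one side of the plane at height $1/2$, and we can shrink $D_i$ within
itself to lie on that side. The plane now misses $U$ and meets the knot in
two points, exhibiting the connected sum. The same argument, with planes at
heights between the intervals $I_j$, gives the statement about split unions.

For the third, change the $k_i$ to zero one at a time. Since satellites with
concordant companions are concordant, this preserves the concordance class,
and it ends at the unlink $L(\bw)$. If the words lie in the commutator
subgroup, all the winding numbers vanish, so Seifert's formula for
satellites shows that the Alexander polynomials do not change. In this case
$Y(\bw;\bk)$ is the splice of $(S^3,J_{k_i})$ with a knot in the homology
sphere obtained by setting $k_i=0$. Casson's invariant is additive under
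splicing~\cite{BoyerNicas}, so it does not change either.

Finally, take the loops to be polygonal and in general position, with a
bounded number of segments for each letter. Projecting to $\R^2$ and
perturbing gives a diagram of $L(\bw)$ with $O((N+q)^2)$ crossings, in which
$d_i\leq N$ parallel strands cross $\rho_i$. The knot $J_k$ has a diagram
with $8k$ crossings and writhe zero. Inserting its $d_i$-fold parallel along
$\rho_i$, with $k=k_i$, adds $8k_id_i^2$ crossings.
\end{proof}

Our model case is the knot
$$K_0=L\big([x_1,[x_2,x_3]];(1,1,1)\big).$$
By Proposition~\ref{prop:Links}, it is slice and has trivial Alexander
polynomial.

\begin{lemma}
\label{lemma:Model}
We have $\dim\HFKa(K_0)>1$ and $\dim\HFa(S^3_{+1}(K_0))>1$.
\end{lemma}

\begin{proof}
Let $w=[x_1,[x_2,x_3]]$, and consider the four-component link
$\Lambda=L(w)\cup U$. Since $w$ becomes trivial when any one variable is set
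to $1$, every proper sublink of $\Lambda$ is an unlink. So if $\Lambda$ were
split, it would be an unlink. This is impossible, as $L(w)$ represents the
non-trivial element $w$ of $\pi_1(S^3-U)\cong F_3$. It follows that the
exterior of $\Lambda$ has incompressible boundary.

The exterior of $K_0$ is obtained from that of $\Lambda$ by attaching three
copies of the exterior of $J_1$, along tori which are incompressible on both
sides. Thus, its fundamental group is non-abelian, and $K_0$ is knotted.
Since $\HFKa$ detects the genus~\cite{OSGenus}, we have $\dim\HFKa(K_0)>1$.

If $\HFa(S^3_{+1}(K_0))$ were one-dimensional, then $\HFKa(K_0)$ would have
dimension at most one in each Alexander grading, by Theorem~1.2
of~\cite{OSLens}. As the Alexander polynomial is trivial, this would force
$\dim\HFKa(K_0)=1$.
\end{proof}


\section{A satellite formula}
\label{sec:Satellite}

Let $\Wh(K)$ denote the untwisted, positively clasped Whitehead double of
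$K$. To a list $\bw=(w_1,\dots,w_q)$, with product $w=w_1\cdots w_q$, we
associate three functions of $\bk$:
\begin{align*}
R^{\mathrm{knot}}(\bw;\bk)&=\dim\HFKa\big(L(w;\bk)\big),\\
R^{\Wh}(\bw;\bk)&=\dim\HFKa\big(\Wh(L(w;\bk))\big),\\
R^{\mathrm{closed}}(\bw;\bk)&=\dim\HFa\big(Y(\bw;\bk)\big).
\end{align*}
Throughout, $R$ stands for any one of the three. Let
$$b_k=\frac{25^k-1}{24},$$
so that $b_0=0$ and $b_1=1$. For $T\subset\{1,\dots,m\}$, let $\one_T$ be the
tuple with ones in the positions belonging to $T$, and zeros elsewhere. The
aim of this section is to prove the following:

\begin{prop}
\label{prop:Multilinear}
For every $\bk$, we have
\begin{equation}
\label{eq:Multilinear}
R(\bw;\bk)=\sum_{S\subset\{1,\dots,m\}}f(S)\prod_{i\in S}b_{k_i},
\end{equation}
where
\begin{equation}
\label{eq:Coefficient}
f(S)=\sum_{T\subset S}(-1)^{|S-T|}R(\bw;\one_T).
\end{equation}
\end{prop}

This reduces to a statement about a single torus. Let $E_k$ denote the
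exterior of $J_k$, with its boundary parameterized by the meridian and the
Seifert longitude.

\begin{lemma}
\label{lemma:Linear}
Let $X$ be a compact, connected, oriented three-manifold with parameterized
torus boundary. Then $\dim\HFa(X\cup E_k)$ is an affine function of $b_k$.
Similarly, for a fixed pattern knot $P$ in the solid torus, the dimension
$\dim\HFKa(P(J_k))$ is an affine function of $b_k$.
\end{lemma}

\begin{proof}
We use three known results.

First, the pairing theorems of Lipshitz, Ozsv\'ath and Thurston
(Theorems~1.3 and~11.19 of~\cite{LOT}) identify each of these groups with
$$H_*\big(\mathcal{A}\boxtimes\CFDa(E_k)\big).$$
Here $\mathcal{A}$ is a bounded $A_\infty$-module over the torus algebra,
which depends only on $X$ or on $P$.

Second, $\CFDa(E_k)$ can be read off from a reduced model for $CFK^-(J_k)$
with horizontally and vertically simplified bases (Theorem~11.26
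of~\cite{LOT}). It has one generator for each basis element, and one chain
of further generators for each horizontal or vertical arrow, depending only
on the direction and length of that arrow. In addition, there is a single
``unstable'' chain, which depends only on $\tau(J_k)$ and the framing. It
joins the generators of the vertical and the horizontal homology.

Third, $J_k$ is alternating, with $\tau(J_k)=0$ and determinant $25^k$. So
its knot Floer homology is thin, of dimension $25^k$
(see~\cite{OSAlternating}). By Lemma~7 of~\cite{Petkova}, $CFK^-(J_k)$ is
then homotopy equivalent to the direct sum of one generator with zero
differential and a number of squares. Each square has four generators,
joined by two horizontal and two vertical arrows of length one. The number
of squares must be $(25^k-1)/4=6b_k$.

The basis given by this decomposition is both horizontally and vertically
simplified. The isolated generator, together with the unstable chain, gives
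a copy of $\CFDa(E_0)$. Each square gives a copy of one fixed type $D$
structure $\mathcal{Q}$. Thus, ignoring gradings,
$$\CFDa(E_k)\simeq\CFDa(E_0)\oplus\mathcal{Q}^{\oplus 6b_k}.$$
The dimension in question is therefore
$$\dim H_*\big(\mathcal{A}\boxtimes\CFDa(E_0)\big)
+6b_k\dim H_*(\mathcal{A}\boxtimes\mathcal{Q}).$$
\end{proof}

\vskip.2cm
\noindent{\bf Proof of Proposition~\ref{prop:Multilinear}.}
Fix $i$, and fix all the $k_j$ with $j\neq i$. Then $L(\bw;\bk)$ is the
satellite with companion $J_{k_i}$ of a fixed link in the solid torus
$S^3-\nbd(U_i)$, and the same is true of $L(w;\bk)$. The satellite operation
preserves Seifert framings. So $\Wh(L(w;\bk))$ is also a satellite with a
fixed pattern, and $Y(\bw;\bk)=X\cup E_{k_i}$ for a fixed $X$. In each case,
Lemma~\ref{lemma:Linear} gives
$$R(\bw;\bk)=R(\bw;\bk)\big|_{k_i=0}
+b_{k_i}\Big(R(\bw;\bk)\big|_{k_i=1}-R(\bw;\bk)\big|_{k_i=0}\Big).$$
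Applying this for $i=1,\dots,m$ in turn, we get
Equations~\eqref{eq:Multilinear} and~\eqref{eq:Coefficient}.
\qed


\section{The permanent as a coefficient}
\label{sec:Permanent}

In this section, we prove Theorems~\ref{thm:Knots} and~\ref{thm:Closed}.

Let $A$ be a non-zero $n\times n$ zero-one matrix. We think of it as a
bipartite graph, whose vertex set $V$ consists of the $n$ rows and the $n$
columns, and whose edge set is $E=\{(i,j)\mid A_{ij}=1\}$. Then $\per(A)$ is
the number of perfect matchings of this graph.

Take the free group on $m=|E|+2n$ generators, indexed by $E\cup V$. We write
them as $x_e$ for the edges, $y_i$ for the rows, and $z_j$ for the columns,
and we list them in this order. For each edge $e=(i,j)$, let
$$w_e=[x_e,[y_i,z_j]],$$
and let $\bw_A$ be the list of these words, in any order. Let $\bk(k,l)$ be
the tuple which equals $k$ on $E$ and $l$ on $V$. According to
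Proposition~\ref{prop:Multilinear},
\begin{equation}
\label{eq:Phi}
R\big(\bw_A;\bk(k,l)\big)=\Phi_A(b_k,b_l),
\quad\text{where}\quad
\Phi_A(s,t)=\sum_{S\subset E\cup V}f(S)\,s^{|S\cap E|}\,t^{|S\cap V|}.
\end{equation}

\begin{prop}
\label{prop:Coefficient}
There is an integer $\kappa_n>0$, depending only on $n$ and on the choice of
$R$, for which the coefficient of $s^nt^{2n}$ in $\Phi_A$ is
$\kappa_n\cdot\per(A)$.
\end{prop}

To define $\kappa_n$, let $K_0^{\#j}$ be the connected sum of $j$ copies of
$K_0$. According to the choice of $R$, let $R_j$ denote
$$\dim\HFKa(K_0^{\#j}),\qquad
\dim\HFKa\big(\Wh(K_0^{\#j})\big),\qquad\text{or}\qquad
\dim\HFa\big(\#^jS^3_{+1}(K_0)\big),$$
and let
\begin{equation}
\label{eq:Kappa}
\kappa_n=\sum_{j=0}^n(-1)^{n-j}\binom{n}{j}R_j.
\end{equation}
We need the following model calculation, whose proof is given after that of
the proposition.

\begin{lemma}
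\label{lemma:Kappa}
In each of the three cases, $\kappa_n>0$ for all $n\geq 1$.
\end{lemma}

\vskip.2cm
\noindent{\bf Proof of Proposition~\ref{prop:Coefficient}.}
The coefficient is the sum of $f(M\cup V)$ over all subsets $M\subset E$
with $n$ elements. Let $T\subset M\cup V$. By the first part of
Proposition~\ref{prop:Links}, in calculating $R(\bw_A;\one_T)$ we may set
the variables outside $T$ equal to $1$. The word $w_e$ survives, unchanged,
if $T$ contains $e$ and both of its endpoints. Otherwise it becomes trivial.

Suppose that $M$ is not a perfect matching. Since there are $2n$ vertices,
some vertex $v$ is not an endpoint of any edge in $M$. For every
$T\subset M\cup V$, the variable belonging to $v$ is then absent from the
surviving words. So $R(\bw_A;\one_T)$ is unchanged when $v$ is added to or
removed from $T$. The terms of Equation~\eqref{eq:Coefficient} cancel in
pairs, and $f(M\cup V)=0$.

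Suppose next that $M$ is a perfect matching. Then $M\cup V$ is the disjoint
union of $n$ triples, each consisting of an edge and its endpoints. Let
$j(T)$ be the number of triples contained in $T$. There are $j(T)$ surviving
words, and no two of them share a variable. After renumbering in order, each
is $[x_1,[x_2,x_3]]$. By the second part of Proposition~\ref{prop:Links}, the
knot associated to the product of the words is $K_0^{\#j(T)}$. The link
associated to the list of words is the split union of $j(T)$ copies of $K_0$
with an unlink. Hence, in all three cases,
$$R(\bw_A;\one_T)=R_{j(T)}.$$
Now sum Equation~\eqref{eq:Coefficient} one triple at a time. The full
triple is counted with sign $+1$, while the signs of its seven proper
subsets add up to $-1$. Thus, $f(M\cup V)=\kappa_n$, which is positive by
Lemma~\ref{lemma:Kappa}.
\qed
\vskip.2cm

\noindent{\bf Proof of Lemma~\ref{lemma:Kappa}.}
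In the first and third cases, the K\"unneth formulas (see~\cite{OSKnots}
and~\cite{OSProperties}) give $R_j=R_1^j$. So $\kappa_n=(R_1-1)^n$, which is
positive by Lemma~\ref{lemma:Model}.

For the second case, let $C(K)$ denote the complex $\widehat{CF}(S^3)$ with
the filtration $\{\Filt_s\}$ induced by $K$. If $K$ is slice, then
$\tau(K)=0$. So $C(K)$ is filtered homotopy equivalent to $\F\oplus B(K)$,
where $\F$ lies in filtration level zero and $B(K)$ is acyclic. For a
finite-dimensional acyclic filtered complex $B$, write
$$\ell(B)=\sum_{s\in\Z}\dim H_*(\Filt_sB).$$
This is additive under direct sums. If it vanishes, then so does the
homology of the associated graded complex of $B$.

For a knot $K$ of genus $g$ with $\tau(K)=0$, Hedden's calculation
(Theorem~1.2 of~\cite{Hedden}) gives
$$\dim\HFKa(\Wh(K))=-8g-7+8\sum_{s=-g}^{g}\dim H_*(\Filt_sC(K)).$$
The sum on the right is $g+1+\ell(B(K))$, so this dimension is
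$1+8\,\ell(B(K))$.

Let $B=B(K_0)$. By the filtered K\"unneth formula (Theorem~7.1
of~\cite{OSKnots}), we have $C(K_0^{\#j})\simeq(\F\oplus B)^{\otimes j}$, and
hence
$$R_j=1+8\sum_{i=1}^{j}\binom{j}{i}\ell(B^{\otimes i}).$$
Substituting into Equation~\eqref{eq:Kappa}, we find that
$\kappa_n=8\,\ell(B^{\otimes n})$. The associated graded complex of
$B^{\otimes n}$ has homology of dimension $(\dim\HFKa(K_0)-1)^n$, which is
positive by Lemma~\ref{lemma:Model}. Thus, $\kappa_n>0$.
\qed
\vskip.2cm

The first two theorems now follow by interpolation.

\vskip.2cm
\noindent{\bf Proof of Theorems~\ref{thm:Knots} and~\ref{thm:Closed}.}
Let $A$ be a non-zero $n\times n$ zero-one matrix. The list $\bw_A$ has total
length $10|E|\leq 10n^2$. By the fourth part of Proposition~\ref{prop:Links},
we can construct in polynomial time diagrams for the knots or manifolds which
define $R(\bw_A;\bk(k,l))$, for all $0\leq k\leq|E|$ and $0\leq l\leq 2n$.
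(Passing to the Whitehead double multiplies the number of crossings by a
bounded factor, and adds two.)

By Equation~\eqref{eq:Phi}, the oracle then supplies the values
$\Phi_A(b_k,b_l)$. The polynomial $\Phi_A$ has degree at most $|E|$ in $s$,
and at most $2n$ in $t$. The integers $b_k$ are distinct, and have $O(k)$
digits. So Lagrange interpolation recovers $\Phi_A$ in polynomial time. By
Proposition~\ref{prop:Coefficient}, this determines $\kappa_n\cdot\per(A)$.
The same procedure, applied to the $n\times n$ identity matrix, determines
$\kappa_n$. Dividing, we obtain $\per(A)$.

Taking $R=R^{\mathrm{knot}}$ proves the first statement of
Theorem~\ref{thm:Knots}. For the second, take $R=R^{\Wh}$. The oracle is
then applied only to untwisted Whitehead doubles of slice knots, and these
are slice, have genus at most one, and have trivial Alexander polynomial.
Taking $R=R^{\mathrm{closed}}$ proves Theorem~\ref{thm:Closed}, in view of the
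third part of Proposition~\ref{prop:Links}.
\qed

\begin{remark}
The theta invariant of an integral homology sphere is a multiple of its
Casson invariant (Theorem~1.2 of~\cite{OSTheta}). So it vanishes on all the
manifolds used in this proof.
\end{remark}


\section{Heegaard diagrams for Seifert surfaces}
\label{sec:Seifert}

We now turn to Theorem~\ref{thm:Top}. We begin by recalling the relevant
facts about sutured manifolds.

Let $F\subset S^3$ be a compact, connected, oriented surface with boundary,
and let $S^3(F)$ be the sutured manifold obtained by cutting $S^3$ along $F$.
An admissible sutured Heegaard diagram $(\Sigma,\alpha,\beta)$ for $S^3(F)$,
with $n$ curves of each kind, gives two $n$-dimensional tori in
$\mathrm{Sym}^n(\Sigma)$. Their intersection points, the {\em generators},
span a complex which computes $SFH(S^3(F))$ and splits according to relative
$\SpinC$ structures~\cite{JuhaszDisks}. The number of generators is the
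permanent of the matrix $\big(|\alpha_i\cap\beta_j|\big)$.

If $F$ is a Seifert surface of genus $g$ for a knot $K$, then
\begin{equation}
\label{eq:Juhasz}
SFH(S^3(F))\cong\HFKa(K,g),
\end{equation}
by Theorem~1.5 of~\cite{JuhaszSurfaces}. If $F$ has minimal genus, the sutured
instanton homology satisfies $SHI(S^3(F))\cong KHI(K,g)$ (see Section~7
of~\cite{KM}). Both $SFH$ and $SHI$ are unchanged by decomposition along a
product disk (see~\cite{JuhaszDisks} and~\cite{KM}). In particular, they are
unchanged when a Hopf band is plumbed onto $F$ (see~\cite{Gabai}).

\begin{lemma}
\label{lemma:Separate}
Suppose that $S^3(F)$ has a Heegaard diagram in which every component of
$\Sigma-(\alpha\cup\beta)$ meets $\partial\Sigma$. Then both
$\dim_\F SFH(S^3(F))$ and $\dim_\C SHI(S^3(F))$ equal the number of
generators.
\end{lemma}

\begin{proof}
Two generators have the same $\SpinC$ structure only if they are connected by
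a domain, which is a linear combination of components of
$\Sigma-(\alpha\cup\beta)$ disjoint from $\partial\Sigma$. There are no such
components. So the diagram is admissible, and distinct generators have
distinct $\SpinC$ structures. This proves the statement for $SFH$. It also
shows that the Euler characteristic of $SFH$, regarded as an element of the
group ring of the free abelian group $H_1(S^3(F);\Z)$, is a signed sum of
distinct monomials, one for each generator.

By a theorem of Li and Ye~\cite{LiYe}, $SHI$ has a grading by $H_1$ modulo
torsion whose Euler characteristic agrees with that of $SFH$, up to a unit.
So $\dim SHI$ is at least the number of generators. By a theorem of Baldwin,
Li and Ye~\cite{BLY}, it is at most the number of generators of any
admissible diagram.
\end{proof}

Our aim, then, is the following:

\begin{prop}
\label{prop:Realize}
Let $A$ be an $n\times n$ zero-one matrix with ones on its diagonal. There is
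a connected surface $F\subset S^3$ for which $S^3(F)$ has a Heegaard diagram
as in Lemma~\ref{lemma:Separate}, with $|\alpha_i\cap\beta_j|=A_{ij}$.
\end{prop}

We obtain $F$ by cutting a fiber surface along arcs. The resulting diagram is
the one which Honda, Kazez and Mati\'c~\cite{HKM} associate to a partial open
book; we include the short derivation. Let $(P,\phi)$ be an open book
decomposition of $S^3$, so that $S^3$ is the quotient of $P\times[0,1]$ which
identifies $(x,1)$ with $(\phi(x),0)$ and collapses $\{x\}\times[0,1]$ for
each $x\in\partial P$.

\begin{lemma}
\label{lemma:Diagram}
Let $a_1,\dots,a_n$ be disjoint, properly embedded arcs in $P$ with connected
complement, and let $F=(P-\bigcup\nbd(a_i))\times\{1\}$. Let $\Sigma$ be the
oriented surface obtained from $P$ by attaching a band $h_i$ at the endpoints
of each $a_i$. Let $\alpha_i$ and $\beta_i$ be the closed curves obtained by
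adding the core of $h_i$ to $a_i$ and to $\phi(a_i)$ respectively. Then, up to
orientation, $(\Sigma,\alpha,\beta)$ is a Heegaard diagram for $S^3(F)$.
\end{lemma}

\begin{proof}
The pages at $1/2$ and at $1$ together form a Heegaard surface for $S^3$. The
complement of $F$ in this surface is $\Sigma$, with
$h_i=\nbd(a_i)\times\{1\}$. In the handlebody $P\times[1/2,1]$, the disks
$a_i\times[1/2,1]$ are bounded by the curves $\alpha_i$. Cutting along them
leaves a product of $F$ with an interval. The same is true of the disks
$\phi(a_i)\times[0,1/2]$ in the other handlebody, which are bounded by the
$\beta_i$. Thus, $\Sigma$ divides $S^3(F)$ into two compression bodies, with
these compressing curves.
\end{proof}

Recall that to {\em stabilize} $(P,\phi)$ along a properly embedded arc $u$, we
attach a band to $P$ at the ends of $u$, and replace $\phi$ by $T_c\circ\phi$.
Here $c$ is the union of $u$ with the core of the band, and $T_c$ is a Dehn
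twist about $c$, of either sign. The result is again an open book for $S^3$.
Its page is obtained by plumbing a Hopf band along $u$, on the appropriate side
of $P$ (see~\cite{Gabai}).

\vskip.2cm
\noindent{\bf Proof of Proposition~\ref{prop:Realize}.}
Starting from the disk, we perform three rounds of stabilizations.

In the first round, we form the boundary connected sum $P_1$ of the disk with
$n$ Hopf bands $Z_1,\dots,Z_n$. Give $Z_j$ coordinates
$(r,\theta)\in[1,2]\times\R/2\pi\Z$, and let $a_j$ and $a_j'$ be the arcs
$$\theta=\pi(r-1)\qquad\text{and}\qquad\theta=-\pi(r-1).$$
These have the same endpoints and disjoint interiors, and they differ by a Dehn
twist. Choose the signs of the Hopf bands so that the monodromy takes $a_j$ to
$a_j'$. We attach the disk along a short arc of the outer circle $\{r=2\}$ of
each $Z_j$, away from the endpoints of $a_j$. Both $P_1-\bigcup a_j$ and
$P_1-\bigcup a_j'$ are connected.

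For each pair $e=(i,j)$ with $i\neq j$ and $A_{ij}=1$, choose a radial arc
$r_e\subset Z_i$ with angle in $(0,\pi)$, and a radial arc $r_e'\subset Z_j$
with angle in $(\pi,2\pi)$. We take all these arcs to be distinct, with
endpoints on $\partial P_1$. Observe that $r_e$ crosses $a_i$ once and misses
$a_i'$, while $r_e'$ crosses $a_j'$ once and misses $a_j$.

In the second round, for each such $e$, we stabilize along an arc in
$P_1-\bigcup a_j'$ which joins the outer endpoints of $r_e$ and $r_e'$. Call the
new band $g_e$. The twisting curves miss all the $a_j'$, so the new monodromy
still takes $a_j$ to $a_j'$.

In the third round, we stabilize along the arcs formed by $r_e$, the core of
$g_e$, and $r_e'$. The twisting curves $c_e$ are disjoint from one another. For
$e=(i,j)$, the curve $c_e$ meets $a_1\cup\dots\cup a_n$ in a single point of
$a_i$, and it meets $a_1'\cup\dots\cup a_n'$ in a single point of $a_j'$. Let
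$(P,\phi)$ be the resulting open book. Then $\phi(a_j)$ is obtained from the
union of $a_j'$ with the curves $c_{(i,j)}$ by smoothing the crossings. So, for
$i\neq j$, it crosses $a_i$ exactly $A_{ij}$ times, and it meets $a_j$ only at
its endpoints.

Apply Lemma~\ref{lemma:Diagram} to the arcs $a_j$, whose complement is still
connected. At $r=1$, the arc $a_j$ lies on the side of $a_j'$ where $\theta$ is
larger, and at $r=2$ it lies on the other side. So when we separate $\alpha_j$
from $\beta_j$ along $h_j$, they cross exactly once. Thus,
$|\alpha_i\cap\beta_j|=A_{ij}$ for all $i$ and $j$.

It remains to check the regions. The arcs $a_j$ and $a_j'$ divide $Z_j$ into two
triangles, whose bases are the two boundary circles. The radial arcs cut each
triangle into pieces, every one of which contains a segment of the base. If the
bands are narrow, part of that segment lies in $\partial\Sigma$. The two thin
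strips between $\alpha_j$ and $\beta_j$ in $h_j$ open into the apexes of the two
triangles. All the other pieces of the bands, and the original disk, meet
$\partial\Sigma$ directly. Finally, smoothing the crossings between the $a_j'$
and the $c_e$ only merges regions. So every component of
$\Sigma-(\alpha\cup\beta)$ meets $\partial\Sigma$.
\qed
\vskip.2cm

\noindent{\bf Proof of Theorem~\ref{thm:Top}.}
Let $F$ be the surface from Proposition~\ref{prop:Realize}. In a fourth round,
plumb Hopf bands onto $F$ along arcs which join one boundary component to each of
the others. This gives a surface $F'$, of genus $g$ say, whose boundary is a knot
$K$. By Lemma~\ref{lemma:Separate} and invariance under Hopf plumbing,
$$\dim_\F SFH(S^3(F'))=\dim_\C SHI(S^3(F'))=\per(A).$$
By Equation~\eqref{eq:Juhasz}, $\dim\HFKa(K,g)=\per(A)\geq 1$. Since $\HFKa$
vanishes in Alexander gradings above the genus, $F'$ has minimal genus. So
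$\dim KHI(K,g)=\per(A)$ as well.

To bound the running time, we keep the surfaces triangulated and piecewise
linear in $\R^3$. Each round consists of $O(n^2)$ plumbings, along arcs which lie
in the surface given by the previous round. These arcs can be chosen to cross
each triangle a bounded number of times. Each new band is a thin twisted strip
which follows its arc at a small distance from the surface, with later bands
passing closer than earlier ones. So one round increases the size of the
description at most polynomially. There are only four rounds, and hence $F'$ is
constructed in polynomial time. A generic projection of its boundary is the
required diagram, and $g$ is read off from its Euler characteristic.

For the last statement, let $A$ be any square zero-one matrix. In polynomial time
we can either find a perfect matching in its bipartite graph, or conclude that
$\per(A)=0$. In the first case, permuting the columns places ones on the diagonal
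without changing the permanent.
\qed

\begin{remark}
The coefficient of $t^g$ in the Alexander polynomial of this knot is the signed
count of the same generators. Up to sign, it is the determinant of a matrix
obtained from $A$ by negating some entries.
\end{remark}


\end{document}
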